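\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.4in]{geometry}
\swapnumbers
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\h}{\mathrm{h}}
\newcommand{\kappabar}{\overline{\kappa}}
\newcommand{\tqed}{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\triangleleft$}}

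\begin{document}

\title{Redshift for the Mahowald invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahowald and Ravenel conjectured that the Mahowald invariant $R$ takes $v_n$-periodic families to $v_{n+1}$-periodic families. This predicts the growth law $|R(\alpha_t)|=\frac{p^{n+1}-1}{p^n-1}|\alpha_t|+O(1)$. We prove the lower bound for every $v_n$-periodic family in a finite spectrum. We prove the upper bound, after passing to a power of the self map, for all $K(n)$-locally detected families when $n=1$ or $p>n+2$, and for $2$-primary families of any height detected by Real-oriented Lubin--Tate theory. For a complex of type $n$, we also show that all but finitely many Mahowald invariants contain a $K(n)$-locally trivial class, and we prove an $E(n+1)$-local form of the conjecture itself.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Lin \cite{Lin80}, the inverse limit of the stunted projective spectra $P_{-N}$ is the $2$-complete $(-1)$-sphere. Gunawardena proved the analogue at odd primes, see \cite{AGM85}. The cell filtration of these spectra turns a nonzero class $\alpha$ in the homotopy of a finite spectrum into a coset $R(\alpha)$ in a higher stem, called its Mahowald invariant or root invariant. The construction refers to no particular height, and yet its values appear to be governed by the chromatic filtration. In \cite{MR87}, Mahowald and Ravenel conjectured that it carries $v_n$-periodic families to $v_{n+1}$-periodic families, and in particular that its values on $v_n$-periodic classes are, with some exceptions, $v_n$-torsion.

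The evidence has come mostly from computation at low heights. Mahowald--Ravenel \cite{MR93} computed $R(p^t)$. They and Sadofsky \cite{Sad92} showed that the $\alpha$-family is sent to the $\beta$-family for $p\geq 5$, and Behrens treated part of this family at $p=3$ \cite{Beh06} and a range of stems at $p=2$ \cite{Beh07}. At arbitrary height, there is work of Shick in $\Ext$ \cite{Shi87}, and Mahowald--Shick's theorem that the Tate spectrum of a telescope vanishes \cite{MS88}. Neither locates $R(\alpha)$ in homotopy. Even its stem has been hard to find: Jones's inequality $|R(\alpha)|\geq 2|\alpha|$ at $p=2$ \cite{Jon85} falls short of the predicted ratio at every height.

A more computable variant replaces the sphere by a ring spectrum $A$, giving the $A$-based Mahowald invariant \cite{Qui22,LLQ22}. Balderrama \cite{Bal22} computed the cohomology of all stunted projective spectra for the fixed points $ER$ of an even-periodic Real Landweber exact spectrum, and deduced that Mahowald invariants based on Real bordism move the Hopf, Kervaire, and $\kappabar$ families up one height at a time. These computations come from a single relation in the cohomology of $BC_2$: modulo the lower $v_i$ and Euler class torsion, $v_n$ is a power of the Euler class times a lift of $v_{n+1}$.

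Our aim is to make this relation act on the Mahowald invariants of finite spectra. Behrens--Carlisle \cite{BC24} have explained how equivariant self maps should produce redshift, and equivariant periodicity is developed by Burklund--Hausmann--Levy--Meier \cite{BHLM26}. Such self maps produce candidates for Mahowald invariants, and thus lower bounds on their stems. The candidates may vanish, and the main problem is to find an upper bound. We show that an upper bound for a whole $v_n$-periodic family follows from the existence of one $E(n+1)$-local Mahowald invariant. We then use the Tate-valued Frobenius to convert this existence problem into a case of Hopkins's chromatic splitting conjecture.

\section{Summary}\label{sec:summary}

Fix a prime $p$ and a height $n\geq 1$. All spectra are $p$-local, and $|v_n|=2(p^n-1)$. A \textit{$v_n$-periodic family} in a finite spectrum $X$ is a sequence
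\[
\alpha_t=j\circ v^t\circ y\in\pi_\ast X,\qquad t\geq 0,
\]
where $V$ is a finite spectrum of type $n$ with $v_n$-self map $v$, and $y\in\pi_\ast V$ and $j\colon V\rightarrow X$ are arbitrary. We set $|R(0)|=\infty$. Write $E_n$ for Lubin--Tate theory, and at $p=2$ write $ER_n=E_n^{\h C_2}$ for its fixed points under the formal inverse.

\begin{defn}\label{def:visible}
A class $\alpha\in\pi_\ast X$ is \textit{visible} if one of the following holds.
\begin{enumerate}
\item It is nonzero in $\pi_\ast L_{K(n)}X$, and either $n=1$ or $p>n+2$.
\item It is nonzero in $\pi_\ast(E_n\otimes X)$.
\item The prime is $2$, and it is nonzero in $\pi_\ast(ER_n\otimes X)$.\tqed
\end{enumerate}
\end{defn}

Our main theorem says that $R$ changes the period of a family from that of $v_n$ to that of $v_{n+1}$.

\begin{theorem}[Sections \ref{sec:line} and \ref{sec:visible}]\label{thm:main}
Every $v_n$-periodic family in a finite spectrum satisfies
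\[
|R(\alpha_t)|\geq\frac{p^{n+1}-1}{p^n-1}\,|\alpha_t|-O(1).
\]
If $\alpha_0$ is visible, then after replacing $v$ by a power we have
\[
|R(\alpha_t)|=\frac{p^{n+1}-1}{p^n-1}\,|\alpha_t|+O(1).
\]
The implied constants depend on the family but not on $t$.
\tqed
\end{theorem}

\begin{ex}
Any class in a positive stem of the sphere extends over a Moore spectrum. So every such class that is detected by $L_{K(1)}S$ generates a family with $|R(\alpha_t)|=(p+1)|\alpha_t|+O(1)$. At $p=2$, the Bredon--L\"offler conjecture \cite{BG95} asserts that $|R(\alpha)|\leq 3|\alpha|$. On these families it therefore holds, and is sharp, up to an additive constant.
\tqed
\end{ex}

\begin{ex}
The class $\kappabar\in\pi_{20}S$ vanishes in $L_1S$, so by the height one telescope conjecture it factors through a complex of type at least $2$. It is detected by $ER_2$, see \cite[Section 8]{Bal22}. Thus it generates a $v_2$-periodic family with $|R(\alpha_t)|=\frac{7}{3}|\alpha_t|+O(1)$.
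\tqed
\end{ex}

When the ambient spectrum has type $n$, we can say more about the invariants themselves. Write $R_A$ for the $A$-based Mahowald invariant.

\begin{theorem}[Section \ref{sec:families}]\label{thm:families}
Let $U$ be a finite spectrum of type $n$ with $v_n$-self map $v$.
\begin{enumerate}
\item For all but finitely many nonzero $\alpha\in\pi_\ast U$, the coset $R(\alpha)$ contains a class that vanishes in $\pi_\ast L_nU$.
\item If $\alpha\in\pi_\ast U$ is visible, then there are integers $t_0\geq 0$ and $l\geq 1$, a complex $M$ of type $n+1$ with $v_{n+1}$-self map $v'$, a map $j\colon M\rightarrow U$, and a class $b\in\pi_\ast L_{n+1}M$ such that
\[
j\circ (v')^s\circ b\in R_{L_{n+1}U}(v^{t_0+ls}\alpha)
\]
for all $s\geq 0$.\tqed
\end{enumerate}
\end{theorem}

Part (1) needs no hypothesis on $p$ or $n$. Part (2) is the conjecture of Mahowald and Ravenel for $U$, in the $E(n+1)$-local category and along an arithmetic progression.

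The lower bound in Theorem \ref{thm:main} comes from a vanishing line in the Adams spectral sequence. The upper bound comes from the following two results, which hold at all primes and heights.

\begin{theorem}[Section \ref{sec:period}]\label{thm:upper}
Let $U$ have type $n$, and let $\alpha\in\pi_\ast U$. If $R_{L_{n+1}U}(\alpha)$ is defined, then
\[
|R(v^t\alpha)|\leq|R_{L_{n+1}U}(v^t\alpha)|\leq\frac{p^{n+1}-1}{p^n-1}\,|v^t\alpha|+O(1)
\]
for $t\geq 0$.
\tqed
\end{theorem}

\begin{theorem}[Section \ref{sec:frob}]\label{thm:frob}
For $U$ of type $n$, the Tate-valued Frobenius induces an equivalence
\[
L_{K(n)}L_{K(n+1)}U\simeq(L_{n+1}U)^{t\Sigma_p}
\]
of spectra under $U$.
\tqed
\end{theorem}

\begin{rmk}
We do not prove the conjecture in full. Our upper bounds do not cover $v_n$-periodic classes that are $K(n)$-locally trivial, and it is only after localization that we identify the invariants with iterates of a self map. The restriction in Definition \ref{def:visible}(1) is the range in which we can quote a computation of $L_{K(n)}L_{K(n+1)}S$. For $n\geq 2$ this computation is taken from the recent preprint \cite{OAI26}, which is used nowhere else.
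\tqed
\end{rmk}

\section{Stunted lens spectra}\label{sec:lens}

Write $G=C_p$, write $\lambda$ for a faithful complex character of $G$, and write $a\colon S^0\rightarrow S^\lambda$ for its Euler class. A $G$-spectrum is \textit{finite} if it is a compact $p$-local genuine $G$-spectrum, and $\Phi$ denotes geometric fixed points. Ordinary spectra are given the trivial action.

For a spectrum $Y$ with $G$-action, set $P_{-2m}(Y)=(S^{-m\lambda}\otimes Y)_{\h G}$, and let $P_{-2m+1}(Y)$ be the cofiber of $\Sigma^{-2m}Y\rightarrow P_{-2m}(Y)$. There are natural cofiber sequences and equivalences
\begin{gather*}
\Sigma^{-N}Y\rightarrow P_{-N}(Y)\rightarrow P_{-N+1}(Y),\qquad (S^{-m\lambda}\otimes Y)^{\h G}\rightarrow Y^{tG}\rightarrow\Sigma P_{-2m}(Y),\\
\colim_m\,(S^{m\lambda}\otimes Y)^{\h G}\simeq Y^{tG}\simeq\lim_N\Sigma P_{-N}(Y).
\end{gather*}
If the action is trivial, then $P_{-N}(Y)=Y\otimes P_{-N}$, where $P_{-N}$ is the stunted lens spectrum with one cell in each dimension $\geq -N$.

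\begin{defn}
The \textit{depth} $N(y)\in\bbZ\cup\{\infty\}$ of $y\in\pi_dY^{tG}$ is the least $N$ such that $y$ has nonzero image in $\pi_{d-1}P_{-N}(Y)$. The depth of a class $\alpha\in\pi_dA$ in an ordinary spectrum is the depth of its image in $A^{tG}$; this is at least $1$. If $N=N(\alpha)$ is finite, then $R_A(\alpha)\subset\pi_{d+N-1}A$ is the set of lifts to the bottom cell of the image of $\alpha$ in $\pi_{d-1}(A\otimes P_{-N})$. When $A$ is finite we write $R(\alpha)$.
\tqed
\end{defn}

At odd primes, the tower of stunted spectra built from $B\Sigma_p$ is a summand of the tower $P_{-N}$. It computes the summand $A^{t\Sigma_p}$ of $A^{tG}$, and $A$ maps into this summand. So this definition agrees with the usual one.

We use two formal properties of depth. An equivariant map can only increase it. Also, under the identification $(S^{m\lambda}\otimes Y)^{tG}\simeq Y^{tG}$, depth in $S^{m\lambda}\otimes Y$ is depth in $Y$ plus $2m$.

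From now on $U$ is a finite spectrum of type $n$ with $v_n$-self map $v$, and
\[
L=L_{n+1}S,\qquad \ell=p^{n+1}-p^n,\qquad\text{so that}\qquad |v_{n+1}|=|v_n|+2\ell.
\]
We recall some standard facts from \cite{HS98} and \cite{HSt99}. Any map between complexes of type $\geq n$ commutes with suitable powers of their $v_n$-self maps. After replacing $v$ by a power, we may assume that $|v|=k|v_n|$, that $v$ has Hurewicz image $v_n^k$ in $BP_\ast\End(U)$, and that left and right multiplication by $v$ on $\End(U)$ are homotopic. We assume this throughout. This loses nothing, as one may treat each residue class of $t$ separately. The homotopy groups of $L_nU=L_{K(n)}U$ are finite. If $Y$ is $E(n+1)$-local, then $Y\otimes v^{-1}U\simeq L_{K(n)}(Y\otimes U)$.

\begin{lemma}\label{lem:tate}
We have $(Y\otimes v^{-1}U)^{tG}=0$ for every $Y$. Moreover, there is an integer $c$ such that $v^{-1}U\otimes P_{-N}\rightarrow v^{-1}U\otimes P_{-N+c}$ is null for all $N$.
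\end{lemma}
\begin{proof}
The ring $(v^{-1}\End(U))^{tG}$ vanishes by \cite{MS88,Kuh04}. This gives the first claim. It also shows that some power of $a$ is equivariantly null on $v^{-1}U$, which gives the second.
\end{proof}

\section{A vanishing line}\label{sec:line}

We start by building a finite $G$-spectrum whose homotopy orbits look like a complex of type $n+1$ to the Adams spectral sequence, but whose geometric fixed points are nontrivial at height $n$. The idea of applying Jeff Smith's idempotents to a $G$-space is due to Kuhn--Lloyd \cite{KL24}. Cohomology has coefficients in $\bbF_p$, and $\Ext$ is taken over the Steenrod algebra.

\begin{lemma}\label{lem:K}
There is a finite $G$-spectrum $K$ with the following properties.
\begin{enumerate}
\item The underlying spectrum of $K$ has type $n+1$, and $K(n)_\ast\Phi K\neq 0$.
\item For some $b$, we have $\Ext^{s,s+i}(H^\ast K,\bbF_p)=0$ whenever $i\leq s|v_{n+1}|-b$.
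\item The restriction $H^\ast(K_{\h G})\rightarrow H^\ast K$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the lens space $S(\bbC[G]^{\oplus p^n})/\mu_p$, where $\mu_p$ acts by scalars. Then $Y^G$ is a disjoint union of $p$ lens spaces of dimension $2p^n-1$. Say that a graded vector space has dimension $(x|y)$ if its even and odd parts have dimensions $x$ and $y$. For $i\leq n$, the $Q_i$-Margolis homology of $H^\ast Y$ has dimension $(p^i|p^i)$. By the Gysin sequence, $K(n+1)_\ast Y$ and $K(n)_\ast Y^G$ both have dimension $(p^{n+1}|p^{n+1})$.

Put $d=2p^n+1$, and consider the partition $((p-1)d,(p-1)(d-1),\ldots,p-1)$, say of the integer $f$. Its hook lengths are prime to $p$, so its Young symmetrizer gives an idempotent $\epsilon\in\bbZ_{(p)}[\Sigma_f]$. If $W$ has dimension $(x|y)$, then
\begin{equation}\label{eq:hook}
\epsilon W^{\otimes f}=0\quad\Longleftrightarrow\quad (p-1)(d-x)>y.
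\end{equation}
In characteristic zero this is the hook theorem \cite{BR87}. It follows in characteristic $p$ because the rank of an idempotent is unchanged by reduction.

Let $K_0=\epsilon\,\Sigma^\infty_+Y^f$. By \eqref{eq:hook} and the K\"unneth theorem, $H^\ast K_0$ has no $Q_i$-homology for $i\leq n$. In the same way, $K(n+1)_\ast K_0$ and $K(n)_\ast\Phi K_0$ are nonzero. At $p=2$, where Morava $K$-theory is not commutative, one applies \eqref{eq:hook} to the $E^\infty$-page of the Atiyah--Hirzebruch spectral sequence, on which $\Sigma_f$ does act by permuting tensor factors. Thus $K_0$ satisfies (1). It satisfies (3) because the map $Y\rightarrow B\mu_p$ is surjective on cohomology and extends over $Y_{\h G}$.

By \cite{AD73,MW81}, a finite module over the Steenrod algebra has the vanishing line in (2) provided that it has no Margolis homology for $Q_0,\ldots,Q_n$ or for a certain finite list of the even-degree operations $P^s_t$ with $s<t$. Smith's construction, applied to a large complex projective space, produces a nonzero finite spectrum $Z$ with even cells and no Margolis homology for these $P^s_t$ \cite[Appendix C]{Rav92}. As $Z$ has type $0$, we may take $K=K_0\otimes Z$.
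\end{proof}

Let $J$ be the cofiber of the evaluation $DK\otimes K\rightarrow S^0$, and define finite $G$-spectra $M_i$ by cofiber sequences
\[
M_i\rightarrow S^0\rightarrow J^{\otimes i}.
\]
Then $M_i$ has a finite filtration with quotients $K\otimes DK\otimes J^{\otimes e}$ for $0\leq e<i$. The map $K\rightarrow K\otimes J$ is null, so the colimit $J^{\otimes\infty}$ satisfies $K\otimes J^{\otimes\infty}=0$. By the thick subcategory theorem, $S^0\rightarrow J^{\otimes\infty}$ is on underlying spectra the finite localization away from type $n+1$. In particular, the cofiber of $\colim_i U\otimes M_i\rightarrow U$ is $v^{-1}U$.

\begin{lemma}\label{lem:section}
For $i$ large, the map $U\otimes\Phi M_i\rightarrow U$ has a section.
\end{lemma}
\begin{proof}
As $\Phi K$ has type at most $n$, the spectrum $U$ lies in the thick subcategory it generates. Thus $U\otimes\Phi J^{\otimes\infty}=0$, and $U\rightarrow U\otimes\Phi J^{\otimes i}$ is null for large $i$ by compactness.
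\end{proof}

\begin{prop}\label{prop:line}
There is a constant $b$ such that any $y\in\pi_\ast U$ of Adams filtration at least $s$ satisfies $|R(y)|\geq s|v_{n+1}|-b$.
\end{prop}
\begin{proof}
Let $I$ be the fiber of $S^0\rightarrow H\bbF_p$. Following \cite{HPS99}, say that a finite $G$-spectrum $M$ has a vanishing line if there are $r$ and $b$ such that
\[
\pi_d\bigl(I^{\otimes s+r}\otimes P_{-2m}(M)\bigr)\rightarrow\pi_d\bigl(I^{\otimes s}\otimes P_{-2m}(M)\bigr)
\]
is zero for all $s\geq 0$ and all $d,m$ with $d+2m\leq s|v_{n+1}|-b$. This property is closed under extensions, with the constants $r$ adding.

We claim that $K\otimes Y$ has a vanishing line for any finite $G$-spectrum $Y$. By Lemma \ref{lem:K}(3) and the Leray--Hirsch theorem,
\[
H^\ast P_{-2m}(K\otimes Y)\cong H^\ast K\otimes H^\ast P_{-2m}(Y).
\]
Filtering by degree in the second factor gives a filtration by Steenrod submodules. Its quotients are sums of copies of $\Sigma^eH^\ast K$, where $e+2m$ is bounded below independently of $m$. By Lemma \ref{lem:K}(2), the Adams $E_2$-page of $P_{-2m}(K\otimes Y)$ therefore vanishes in a region of the required form. In this region, a class in the image of the displayed map with $r=1$ lifts arbitrarily far up the Adams tower. It is then zero, as these spectra are bounded below and of finite type. This proves the claim.

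It follows that $M=U\otimes M_i$ has a vanishing line. Choose $i$ as in Lemma \ref{lem:section}. By naturality of the map from geometric fixed points to the Tate construction, the map $U\rightarrow\Sigma P_{-2m}(U)$ factors through $\Sigma P_{-2m}(M)$ for every $m$. Thus for $s\geq r$, a class $y\in\pi_dU$ of filtration at least $s$ has depth greater than $2m$ whenever $d-1+2m\leq(s-r)|v_{n+1}|-b$. As $|R(y)|=d+N(y)-1$, the proposition follows after enlarging $b$.
\end{proof}

\begin{lemma}\label{lem:filt}
There is a constant $c$ such that $v^t$ has Adams filtration at least $kt-c$ for all $t$.
\end{lemma}
\begin{proof}
We work in $H\bbF_p$-synthetic spectra \cite{Pst23}. A map of finite spectra has Adams filtration at least $s$ exactly when its synthetic analogue is divisible by $\tau^s$, see \cite[Section 9]{BHS23}. Call a complex $V$ of type $\geq n$ good if it is the realization of a compact synthetic spectrum $\widetilde V$ with a self map $\widetilde v$ of filtration $k'$ realizing a $v_n$-self map of degree $k'|v_n|$, for some $k'\geq 1$. By compactness, the identity of $V$ lifts to maps $\nu V\rightarrow\widetilde V\rightarrow\nu V$, at the cost of a finite shift in filtration. So the lemma holds for good complexes.

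The type $n$ complex on which Hopkins and Smith first construct a self map is good, as that map is detected in the Adams spectral sequence by a lift of a power of $v_n$ \cite[Section 4]{HS98}. Let $g\colon V\rightarrow V'$ be a map of good complexes. After passing to powers of the self maps, $g$ commutes with them. Lift $g$ to a map $\widetilde g$, again with a shift. Then $\widetilde g\widetilde v-\widetilde v'\widetilde g$ is killed by a power of $\tau$, and after multiplying $\widetilde g$ by this power we obtain a self map of its cofiber. This shows that the cofiber of $g$ is good. By the thick subcategory theorem $U$ is a retract of a good complex, and the inclusion and retraction commute with powers of the self maps.
\end{proof}

\begin{cor}\label{cor:lower}
The lower bound in Theorem \ref{thm:main} holds.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:line} and Lemma \ref{lem:filt} to $V$. As $j$ can only increase depth, we find
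\[
|R(\alpha_t)|\geq|R(v^ty)|\geq kt|v_{n+1}|-O(1),
\]
whereas $|\alpha_t|=kt|v_n|+|y|$.
\end{proof}

\section{Periodicity}\label{sec:period}

An upper bound on the depth of $v^t\alpha$ amounts to control over how much depth is lost on multiplying by $v^{-t}$. This makes sense once we localize, and the following theorem gives exact control on $U\otimes M_i$. It is a local version of the periodicity considered in \cite{BC24,BHLM26}, and in this form it has a short proof.

\begin{theorem}\label{thm:period}
Let $M=U\otimes M_i$. After replacing $v$ by a power, there is an equivalence
\[
w\colon\Sigma^{|v|}L\otimes M\rightarrow S^{-k\ell\lambda}\otimes L\otimes M
\]
of $L$-modules with $G$-action whose image in $\pi_\ast(L\otimes\End(M))^{tG}$ is $v$. Its underlying map is the localization of a $v_{n+1}$-self map of $M$.
\end{theorem}
\begin{proof}
Write $E=E_{n+1}$, write $\kappa$ for its residue field, and let $E^s=E^{\otimes s+1}$. By the Hopkins--Ravenel theorem \cite[Chapter 8]{Rav92}, $L$ lies in the thick tensor ideal generated by $E$. Thus for any exact functor $F$ there is a spectral sequence $\pi_\ast F(E^s)\Rightarrow\pi_\ast F(L)$, with a horizontal vanishing line at a finite page that is independent of $F$. Consider the cosimplicial rings
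\[
\calO^s=\bigoplus_{m\in\bbZ}\pi_\ast(S^{-m\lambda}\otimes E^s)^{\h G},\qquad\calN^s=\bigoplus_{m\in\bbZ}\pi_\ast(S^{-m\lambda}\otimes E^s\otimes\End(M))^{\h G}.
\]
The first maps to the center of the second. The second is the $E_1$-page of a multiplicative spectral sequence whose abutment is the ring in which we seek $w$.

We first find $w$ modulo an ideal. The ring $\calO^s$ is obtained from $\pi_\ast E^s[[z]]/([p](z))$ by adjoining an invertible Thom class, and $a$ is a unit multiple of $z$. Modulo $I_n=(p,v_1,\ldots,v_{n-1})$ we have
\[
[p](z)=z^{p^n}h(z),\qquad h(0)=u_n.
\]
Let $\frp_s=(I_n,h)\subset\calO^s$. As $u_n$ is a nonzerodivisor on $\pi_\ast E^s/I_n$, the ring $\calO^s/\frp_s$ has no $z$-torsion. Thus $\frp_s$ is the kernel of $\calO^s\rightarrow(\calO^s/I_n)[a^{-1}]$, and so these ideals are preserved by the cosimplicial operators. The congruence $h\equiv u_n\pmod z$ gives $\kappa[[u_n,z]]/(h)\cong\kappa[[z]]$. Modulo $u_n$, the series $h$ is a unit multiple of $z^\ell$. It follows that
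\begin{equation}\label{eq:relation}
u_n=(\text{unit})\cdot z^\ell\qquad\text{in }\kappa[[u_n,z]]/(h).
\end{equation}
This is the relation from \cite{Bal22} mentioned in the introduction. As $E^0BG$ is local, we may therefore choose a homogeneous unit $w_0\in\calO^0$, of degree $|v_n|$ and with $m=\ell$, such that
\[
v_n\equiv a^\ell w_0\pmod{\frp_0}.
\]
Both $v_n$ and $a$ are cocycles modulo $\frp_1$, and $a$ is a nonzerodivisor there. Hence $d^0w_0\equiv d^1w_0\pmod{\frp_1}$.

Next we claim that a power of $\frp_0$ annihilates $\calN^0$. It suffices to consider the summand $\calN=\pi_\ast(E\otimes\End(M))^{\h G}$, which is finitely generated over the Noetherian ring $E^\ast BG$. It is an algebra over $E_\ast\End(U)$, so is annihilated by a power of $I_n$. The minimal primes over $I_n$ are $(I_n,z)$ and $(I_n,h)$, and the only other prime containing $I_n$ is the maximal ideal. The cofiber of $a$ is built from two free cells, and the underlying spectrum of $M$ has type at least $n+1$, so $u_n$ acts nilpotently on $\calN/z\calN$. By Nakayama's lemma, $\calN$ vanishes at $(I_n,z)$. This proves the claim. As $\frp_1$ is generated by the image of $\frp_0$, a power of $\frp_1$ annihilates $\calN^1$.

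Because $p\in\frp_1$, we have $d^0w_0^{p^e}\equiv d^1w_0^{p^e}\pmod{\frp_1^{e+1}}$. So a power of $w_0$ is a central cocycle in $\calN^\bullet$. A power of $p$ vanishes in this ring. By the Leibniz rule and the horizontal vanishing line, some power $w_0^k$ and its inverse are permanent cycles. We may take this $k$ to be the exponent attached to $v$, by passing to powers of both. Let $w$ be a class detected by $w_0^k$. Classes of positive filtration are nilpotent, so $w$ is a unit.

Now compare $w$ and $v$ in $\pi_\ast(L\otimes\End(M))^{tG}$. The image of $w-v$ in $\pi_\ast(E\otimes\End(M))^{tG}$ is $(a^\ell w_0)^k-v_n^k$, which lies in $\frp_0$ and so is nilpotent. By the horizontal vanishing line, $w-v$ is itself nilpotent. As $v$ is central and $p$ is nilpotent in this ring, $w^{p^e}=v^{p^e}$ for large $e$.

Finally, the underlying map of $w$ is a unit in $\pi_{k|v_{n+1}|}(L\otimes\End(M))$. After passing to a power, it differs from a central $v_{n+1}$-self map by a unit of the finite ring $\pi_0(L\otimes\End(M))$. After a further power the two agree.
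\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The first inequality holds because $U\rightarrow L\otimes U$ can only increase depth. For the second, we must show that $N(v^t\alpha)\leq 2k\ell t+O(1)$, where depth is measured in $L\otimes U$. This depth is nondecreasing in $t$, so we are free to replace $v$ by a power.

Choose $i$ as in Lemma \ref{lem:section}, put $M=U\otimes M_i$, and let $\eta\colon U\rightarrow M\otimes DM_i$ be given by coevaluation. The composite of $\eta$ with the map induced by $M_i\rightarrow S^0$ is the natural map $U\rightarrow U\otimes DM_i$. The section in Lemma \ref{lem:section} is adjoint to a retraction of this map on geometric fixed points. Thus $\Phi\eta$ has a retraction. By compactness, for some $c$ there is then an equivariant map
\[
r\colon M\otimes DM_i\rightarrow S^{c\lambda}\otimes U,\qquad r\eta=a^c.
\]
Tensoring with $L$, we find $N(\eta\alpha)\leq N(\alpha)+2c$.

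By Theorem \ref{thm:period}, multiplication by $v$ on $\pi_\ast(L\otimes M\otimes DM_i)^{tG}$ is induced by the equivalence $w\otimes DM_i$, and so raises depth by exactly $2k\ell$. Therefore
\[
N(v^t\alpha)\leq N(v^t\eta\alpha)=N(\eta\alpha)+2k\ell t\leq N(\alpha)+2c+2k\ell t,
\]
and $N(\alpha)$ is finite by assumption.
\end{proof}

\section{The Frobenius}\label{sec:frob}

It remains to find classes of finite depth in $L\otimes U$, and for this we need to understand its Tate spectrum. A $p$-local $\bbE_\infty$ ring $A$ has a natural Frobenius $\varphi\colon A\rightarrow A^{t\Sigma_p}$, which is a map of $\bbE_\infty$ rings \cite[Section IV.1]{NS18}. Let $W$ be the complex reduced standard representation of $\Sigma_p$. On $\pi_{2m}A$, the Frobenius is the composite of the total power operation with the canonical map:
\[
\pi_{2m}A\rightarrow\pi_{2m}(S^{-mW}\otimes A)^{\h\Sigma_p}\rightarrow\pi_{2m}A^{t\Sigma_p}.
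\]
For $A=E_{n+1}$, the following is close to the computation of Ando--Morava--Sadofsky \cite{AMS98}. The point of using $\varphi$ is that it is natural, so the computation descends.

\begin{prop}\label{prop:frob}
Let $A$ be one of $E_{n+1}$, $ER_{n+1}$, and $L_{K(n+1)}S$. Then $v$ acts invertibly on $(A\otimes U)^{t\Sigma_p}$, and $\varphi$ induces an equivalence
\[
A\otimes v^{-1}U\simeq(A\otimes U)^{t\Sigma_p}
\]
of spectra under $U$.
\end{prop}
\begin{proof}
The map $\varphi\otimes U$ is a map under $U$ because $\varphi$ is unital. In each case $A=E^{\h H}$, where $E=E_{n+1}$ and $H$ is a closed subgroup of the Morava stabilizer group. The $K(n+1)$-local descent tower for $A\rightarrow E$ is pro-constant with value $A$. For the sphere this is the Hopkins--Ravenel theorem. For $ER_{n+1}$ it holds because $E$ is the cofiber of a nilpotent class $x\in\pi_1ER_{n+1}$ \cite[Sections 3 and 5]{Bal22}. Exact functors preserve the limit of such a tower. It therefore suffices to prove the proposition for each term $B$ of the cobar construction. This is an even-periodic $\bbE_\infty$ ring, and $\pi_0B$ is the ring of continuous functions $H^s\rightarrow\pi_0E$ \cite{DH04}. In particular, $\pi_0B/I_n\cong\kappa'[[u_n]]$ for a perfect ring $\kappa'$.

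By Weierstrass preparation, $\pi_\ast B^{tG}$ is flat over $\pi_\ast B$, and hence so is its summand $\pi_\ast B^{t\Sigma_p}$. So $p,v_1,\ldots,v_{n-1}$ is a regular sequence on both. As in the proof of Theorem \ref{thm:period}, we have $\pi_0B^{tG}/I_n\cong\kappa'((z))$. Taking $\bbF_p^\times$-invariants gives
\[
\pi_0B^{t\Sigma_p}/I_n\cong\kappa'((e)),\qquad e=\prod_{i=1}^{p-1}[i](z),
\]
and the image of $\pi_0B^{\h\Sigma_p}$ in this ring is $\kappa'[[e]]$. Here $e$ is the Euler class of $W$. By \eqref{eq:relation}, $u_n$ is $e^{p^n}$ times a unit of $\kappa'[[e]]$. In particular $v_n$ is invertible modulo $I_n$.

In a complex orientable ring, the class of $v_i$ modulo $I_i$ does not depend on the orientation. Thus $\varphi(v_i)\equiv v_i\pmod{I_i}$. Let $u\in\pi_2B$ be a unit with $v_n=u_nu^{p^n-1}$. The total power of $u$ is a Thom class, so $\varphi(u)$ is $eu$ times a unit of $\kappa'[[e]]$. The equation $\varphi(v_n)\equiv v_n$ now says that $\varphi(u_n)e^{p^n-1}$ is a unit multiple of $e^{p^n}$. So $\varphi$ induces a ring map
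\[
\kappa'[[u_n]]\rightarrow\kappa'[[e]],\qquad u_n\mapsto(\text{unit})\cdot e.
\]
Modulo $e$ this is the $p$th power map of $\kappa'$, which is bijective. By completeness, the ring map is an isomorphism.

We have shown that $\varphi\colon v_n^{-1}\pi_\ast B/I_n\rightarrow\pi_\ast B^{t\Sigma_p}/I_n$ is an isomorphism. By regularity, the same holds with $I_n$ replaced by an invariant ideal $(p^{i_0},\ldots,v_{n-1}^{i_{n-1}})$. This proves the proposition when $U$ is a generalized Moore spectrum. The general case follows from the thick subcategory theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
The fiber $F$ of $L\rightarrow L_{K(n+1)}S$ is $E(n)$-local, so $F\otimes U\simeq F\otimes v^{-1}U$. Its Tate spectrum vanishes by Lemma \ref{lem:tate}. Thus $(L\otimes U)^{t\Sigma_p}\simeq(L_{K(n+1)}U)^{t\Sigma_p}$, and Proposition \ref{prop:frob} applies.
\end{proof}

\section{Visible classes}\label{sec:visible}

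We use the following cases of chromatic splitting.

\begin{theorem}\label{thm:csc}
If $p>n+2$, or if $n=1$ and $p=3$, then
\[
L_{K(n)}L_{K(n+1)}S\simeq L_{K(n)}(S^0\oplus S^{-1}).
\]
If $n=1$ and $p=2$, then
\[
L_{K(1)}L_{K(2)}S\simeq L_{K(1)}(S^0\oplus S^{-1}\oplus\Sigma^{-2}S/2\oplus\Sigma^{-3}S/2).
\]
In each case, the inclusion of the first summand is the unit.
\qed
\end{theorem}

For $n=1$, this is due to Hopkins and Shimomura--Yabe when $p\geq 5$ \cite{Hov95,SY95}, to Goerss--Henn--Mahowald when $p=3$ \cite{GHM14}, and to Beaudry--Goerss--Henn when $p=2$ \cite{BGH22}. For general $n$ and $p>n+2$, it is the coheight one case of part (b) of the main theorem of \cite{OAI26}.

A nonzero class in a Tate spectrum can have infinite depth. So there are two things to check in the next proposition: that $\alpha$ survives to the Tate spectrum, and that it does not land in a $\lim^1$ term.

\begin{prop}\label{prop:finite}
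A visible class $\alpha\in\pi_dU$ has finite depth in $L\otimes U$.
\end{prop}
\begin{proof}
Suppose first that $\alpha$ satisfies Definition \ref{def:visible}(1). By Theorems \ref{thm:frob} and \ref{thm:csc}, the group $\pi_d(L\otimes U)^{t\Sigma_p}$ is finite and $\alpha$ is nonzero in it. Its subgroup of classes of infinite depth is $\lim^1$ of a tower of summands of the groups $\pi_d(L\otimes U\otimes P_{-N})$. These groups are countable, as the $E(n+1)$-based Adams spectral sequence has countable $E_1$-page and a horizontal vanishing line. But $\lim^1$ of a tower of countable groups is either zero or uncountable \cite{Gra66}. Here it must be zero.

In the other two cases, let $(B,A)$ be $(E_n,E_{n+1})$ or $(ER_n,ER_{n+1})$, so that $\alpha$ is nonzero in $B\otimes U\simeq B\otimes v^{-1}U$. As $A$ is $E(n+1)$-local, it suffices to show that $\alpha$ has finite depth in $A\otimes U$.

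The ring $C=\pi_0(E_n\otimes E_{n+1})$ is flat over the local ring $\pi_0E_n$, and $C/I_n\neq 0$, so it is faithfully flat. By Landweber exactness, for any spectrum $Y$ the map
\[
\pi_\ast(E_n\otimes Y)\rightarrow\pi_\ast(E_n\otimes E_{n+1}\otimes Y)\cong C\otimes_{\pi_0E_n}\pi_\ast(E_n\otimes Y)
\]
is therefore injective. At $p=2$, Lubin--Tate spectra are Real oriented and Real Landweber exact \cite{HS20}, so the same holds for $C_2$-equivariant homotopy groups. Taking $Y=v^{-1}U$, we find in both cases that $\alpha$ is nonzero in $A\otimes v^{-1}U$. By Proposition \ref{prop:frob}, it is nonzero in $(A\otimes U)^{tG}$.

The groups $T_m=\pi_d(S^{-m\lambda}\otimes A\otimes U)^{\h G}$ are finitely generated modules over $\pi_0E_{n+1}$. For $A=E_{n+1}$ this follows from the Thom isomorphism. For $A=ER_{n+1}$ it then follows because $\pi_0A=\pi_0E_{n+1}$ and $A/x\simeq E_{n+1}$ with $x$ nilpotent \cite{Bal22}. If $\alpha$ had infinite depth, then its lifts to each $T_m$ would form a nonempty coset of a submodule. These cosets are compact, so there would be a compatible sequence of lifts. However, $\lim_mT_m=0$, because $\lim_m(S^{-m\lambda}\otimes A\otimes U)^{\h G}=0$. This would force $\alpha$ to vanish in the Tate spectrum.
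\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Corollary \ref{cor:lower}. Suppose that $\alpha_0$ is visible. Then it is nonzero in $B\otimes X$, where $B$ is one of $L_{K(n)}S$, $E_n$, and $ER_n$. We have $B\otimes X\simeq\lim_I B\otimes X\otimes S/I$ for a tower of generalized Moore spectra $S/I$ of type $n$ \cite{HSt99}, and the terms of this tower have finite homotopy groups. So for some $U=X\otimes S/I$, the image $\alpha$ of $\alpha_0$ in $\pi_\ast U$ is visible.

After replacing $v$ by a power, the composite $V\rightarrow X\rightarrow U$ commutes with $v_n$-self maps. The image of $\alpha_t$ in $\pi_\ast U$ is then $v^t\alpha$, and so $|R(\alpha_t)|\leq|R(v^t\alpha)|$. Proposition \ref{prop:finite} and Theorem \ref{thm:upper} give the upper bound.
\end{proof}

\begin{rmk}
All we used from Theorem \ref{thm:csc} is that $\pi_\ast L_{K(n)}U\rightarrow\pi_\ast L_{K(n)}L_{K(n+1)}U$ is injective with countable target. Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{BMR26} prove that $L_{K(n)}S\rightarrow L_{K(n)}L_{K(n+1)}S$ splits whenever $p-1\nmid n$. In that larger range, only the countability would be needed to extend our results.
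\tqed
\end{rmk}

\section{Torsion and periodic families}\label{sec:families}

We finish by proving Theorem \ref{thm:families}. Both parts rest on the following lemma, which says that in high degrees the height $n$ part of the indeterminacy of a Mahowald invariant is already present before inverting $v$.

\begin{lemma}\label{lem:lift}
Let $A$ be $U$ or $L\otimes U$. There is an integer $d_0$ such that whenever $d+N\geq d_0$, the groups $\pi_d(A\otimes P_{-N})$ and $\pi_d(v^{-1}A\otimes P_{-N})$ have the same image in $\pi_d(L_nU\otimes P_{-N})$.
\end{lemma}
\begin{proof}
Take $c$ as in Lemma \ref{lem:tate}, and let $Q_N$ be the $N$-fold suspension of the fiber of $P_{-N}\rightarrow P_{-N+c}$. Every class in $\pi_d(v^{-1}A\otimes P_{-N})$ lifts to $\pi_{d+N}(v^{-1}A\otimes Q_N)$. By James periodicity, the finite complexes $Q_N$ have only finitely many homotopy types, so we may fix one such type $Q$. The graded group $\pi_\ast(L_nU\otimes Q)$ is finite in each degree and $v$-periodic. The image in it of $\pi_\ast(v^{-1}A\otimes Q)$ is therefore generated over $\bbZ[v^{\pm 1}]$ by finitely many classes from $\pi_\ast(A\otimes Q)$. In large degrees, only positive powers of $v$ are needed.
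\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}(1)]
Let $\alpha\in\pi_dU$ be nonzero with $d\geq d_0$. This excludes only finitely many classes. Put $N=N(\alpha)$ and choose $\beta\in R(\alpha)$. The indeterminacy of $R(\alpha)$ is the image of the boundary map
\[
\partial\colon\pi_d(U\otimes P_{-N+1})\rightarrow\pi_{d+N-1}U.
\]
By Lemma \ref{lem:tate}, the image of $\alpha$ in $v^{-1}U\otimes P_{-N}$ is zero. So after inverting $v$ we have $\beta=\partial\gamma$ for some $\gamma\in\pi_d(v^{-1}U\otimes P_{-N+1})$. By Lemma \ref{lem:lift}, there is a class $\gamma'\in\pi_d(U\otimes P_{-N+1})$ with the same $L_n$-localization as $\gamma$. Then $\beta-\partial\gamma'$ lies in $R(\alpha)$ and vanishes in $L_nU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}(2)]
Put $A=L\otimes U$, and write $N_t$ for the depth of $v^t\alpha$ in $A$. By Proposition \ref{prop:finite} and Theorem \ref{thm:upper}, the integers $N_t-2k\ell t$ are bounded above. Choose $t_0$ to maximize this quantity among those $t$ with $|v^t\alpha|\geq d_0$. Set $d=|v^{t_0}\alpha|$ and $N=N_{t_0}$.

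By Lemma \ref{lem:section}, for large $i$ there is a class $y\in\pi_d(A\otimes M_i)^{tG}$ lifting the image of $v^{t_0}\alpha$ in $\pi_dA^{tG}$. The cofiber of $\colim_iA\otimes M_i\rightarrow A$ is $v^{-1}A\simeq L_nU$. Lemma \ref{lem:lift} therefore implies that
\[
\colim_i\pi_{d-1}P_{-N+1}(A\otimes M_i)\rightarrow\pi_{d-1}P_{-N+1}(A)
\]
is injective. The image of $y$ in the target is zero by the definition of $N$. So after increasing $i$, the class $y$ vanishes in $P_{-N+1}(A\otimes M_i)$. Let $M=U\otimes M_i$, with its natural map $j\colon M\rightarrow U$. The image of $y$ in $P_{-N}(L\otimes M)$ then comes from a class $b\in\pi_{d+N-1}(L\otimes M)$ on the bottom cell.

Theorem \ref{thm:period} provides an equivalence $w$ that induces some power $v^l$ on Tate spectra, and whose underlying map is a $v_{n+1}$-self map $v'$. Apply $w^s$ and then $j$. We find that the image of $v^{t_0+ls}\alpha$ in $A\otimes P_{-N-2k\ell ls}$ comes from the class $j\circ(v')^s\circ b$ on the bottom cell. In particular $N_{t_0+ls}\geq N+2k\ell ls$. By the choice of $t_0$ this is an equality, and so $j\circ(v')^s\circ b\in R_A(v^{t_0+ls}\alpha)$.
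\end{proof}

\end{document}
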